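\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Th}{\operatorname{Th}}
\newcommand{\ch}{\operatorname{ch}}

\begin{document}
\title[Compact Oka realizations]{Compact Oka realizations, fundamental groups,\newline and rational homotopy types}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every connected finite CW complex $T$ and every $k$, we construct a compact Oka manifold with a map to $T$ that induces isomorphisms on fundamental groups and on rational homotopy groups up to degree $k$. Thus, in any fixed range of degrees, neither compact complex manifolds nor compact Oka manifolds are subject to any rational homotopical restriction. The statement about fundamental groups of compact complex manifolds is a theorem of Taubes; here the higher rational homotopy is prescribed with it. In particular, every finite stage of a simply connected minimal Sullivan algebra of finite type comes from a simply connected compact Oka manifold, and every simply connected finite complex is a rational homotopy retract of such a manifold. The construction uses cubulated hyperbolic groups, their Anosov representations, and a divisor that removes the excess fundamental group without changing rational homology in the given range.
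\end{abstract}
\maketitle

\section{Introduction}

Forstneri\v c and L\'arusson asked whether there are any restrictions on the homotopy type of a compact Oka manifold \cite{FL11}. Without compactness the answer is known. Guo, Kusakabe and Wang proved that every countable finite-dimensional CW complex is homotopy equivalent to an Oka manifold \cite[Thm.~1.1]{GKW26}, in response to a question of Gromov \cite[0.7.B$''$]{Gro89}. A compact manifold satisfies Poincar\'e duality, so the corresponding problem is to prescribe the homotopy type in a given range of degrees, the dimension being allowed to grow. We solve this problem for the fundamental group together with the rational homotopy type. To our knowledge, the result is new even for compact complex manifolds.

Complex manifolds are Hausdorff and second countable. A complex manifold $Y$ is \emph{Oka} if holomorphic maps to $Y$ defined near compact convex subsets of Euclidean spaces are uniform limits of entire maps \cite{For17}. Homology and cohomology have rational coefficients unless others are indicated. For a discrete group $G$ acting on $Y$, we write $Y_{hG}=EG\times_GY$ and $H^G_*(Y)=H_*(Y_{hG})$. If $G$ acts properly on a manifold or cell complex $Y$, then $H^G_*(Y)=H_*(Y/G)$. A space is \emph{$r$-acyclic} if its reduced rational homology vanishes in degrees at most $r$.

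\subsection*{Compact realizations}

\begin{theorem}[compact Oka realizations]\label{intro:main}
Let $T$ be a connected finite CW complex and let $k\ge2$. There are a connected compact Oka manifold $Z$ and a continuous map $f:Z\to T$ such that
\[
f_*:\pi_1(Z)\longrightarrow\pi_1(T)
\qquad\text{and}\qquad
f_*:\pi_i(Z)\otimes\Q\longrightarrow\pi_i(T)\otimes\Q\quad(2\le i\le k)
\]
are isomorphisms. The map $f$ also induces isomorphisms on cohomology in degrees at most $k$, with coefficients in any local system of rational vector spaces on $T$.
\end{theorem}

Taubes showed that every finitely presented group is the fundamental group of a compact complex threefold \cite{Tau92}. Panov and Petrunin gave another proof, by resolving twistor spaces of orbifolds \cite{PP12}. These constructions do not prescribe the higher homotopy groups. Bosio and Meersseman found compact complex manifolds with arbitrary torsion in their cohomology \cite{BM06}. The K\"ahler case is very different: compact K\"ahler manifolds are formal \cite{DGMS75}, and the fundamental groups of those that are Oka are virtually abelian \cite[Thm.~1.5]{GKW26}.

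We do not control the torsion of the higher homotopy groups or the dimension of $Z$. The integral version of Theorem~\ref{intro:main} is stated as Problem~\ref{prob:integral}.

\subsection*{Minimal models and cohomology rings}

\begin{corollary}\label{intro:rational}
Let $k\ge2$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Let $(\bigwedge V,d)$ be a simply connected minimal Sullivan algebra of finite type. There is a simply connected compact Oka manifold whose minimal model has $(\bigwedge V^{\le k},d)$ as its subalgebra generated in degrees at most $k$.
\item Every graded-commutative $\Q$-algebra $H$ of finite type with $H^0=\Q$ and $H^1=0$ agrees in degrees at most $k$ with the cohomology ring of a simply connected compact Oka manifold.
\item Every simply connected finite CW complex is a rational homotopy retract of a simply connected compact Oka manifold.
\item Some simply connected compact Oka manifold has the rational homotopy type of no simply connected algebraic manifold and of no simply connected compact K\"ahler manifold.
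\end{enumerate}
\end{corollary}

\begin{corollary}\label{intro:groups}
If a group $\pi$ has a classifying space with finite $(k+1)$-skeleton, where $k\ge2$, then there is a compact Oka manifold $Z$ with $\pi_1(Z)\cong\pi$ and $\pi_i(Z)\otimes\Q=0$ for $2\le i\le k$.
\end{corollary}

\subsection*{The construction}

We first write $T$, up to homotopy, as the quotient of a CAT(0) cube complex by a hyperbolic group $\Gamma$ with torsion. Leary and Nucinkis realized every homotopy type as a classifying space for proper actions \cite{LN01}, and Januszkiewicz and \'Swi\k{a}tkowski did so for finite complexes with hyperbolic groups \cite{JS06}. We need a cubical version, which we deduce from Otto's finite groups without short coset cycles \cite{Ott12}.

By a theorem of Douba, Fl\'echelles, Weisman and Zhu, $\Gamma$ has an Anosov representation \cite{DFWZ}. Such representations have cocompact domains of discontinuity in flag manifolds \cite{GW12,KLP18}, and the resulting compact complex manifolds were studied by Dumas and Sanders \cite{DS20}. Two unwanted contributions remain: the cohomology of the flag manifold, and the kernel of $\Gamma\to\pi_1(T)$.

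We remove the first with a frame bundle, made compact by the methods of Calabi--Eckmann and Samelson \cite{CE53,Sam53}. To remove the second, we arrange that the kernel is normally generated by one element $\tau$ of prime order, and we insert a divisor along which $\tau$ acts as a complex reflection. Such a divisor would ordinarily create new cohomology. Here it creates none in the given range, because the fixed locus of $\tau$ carries the same equivariant homology as the ambient manifold. This condition was suggested by Leary's form of the Kan--Thurston theorem, in which the fixed set of an involution has the homology of the quotient \cite{Lea13}. The Oka property follows from a recent theorem of An, Du, Guo, Wang and Xie \cite{ADGWX26}; the construction and the topology of $Z$ do not depend on that theorem.

Section~\ref{sec:groups} constructs $\Gamma$, and Section~\ref{sec:fibres} constructs the rationally acyclic fibres. Section~\ref{sec:domains} combines them in a cocompact action. Theorem~\ref{intro:main} is proved in Section~\ref{sec:compact} and the corollaries in Section~\ref{sec:consequences}.

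\section{Hyperbolic groups with prescribed quotients}\label{sec:groups}

A cube complex satisfies the \emph{no-square condition} if every vertex link is a flag simplicial complex without induced $4$-cycles. The universal cover of a connected finite complex with this property is CAT(0) and Gromov hyperbolic \cite[\S4.2]{Gro87}, \cite[App.~I]{Dav08}. A cubical action is \emph{without inversions} if the stabilizer of each cube fixes that cube pointwise.

\subsection{Cube complexes from coset geometries}

Let $G$ be a group generated by involutions indexed by a finite set $E$. For $\alpha\subset E$, let $G_\alpha$ be the subgroup generated by those indexed by $\alpha$. A \emph{coset cycle} of length $n\ge2$ is a family $(g_i,\alpha_i)_{i\in\Z/n}$ such that
\[
g_{i+1}\in g_iG_{\alpha_i},\qquad
g_iG_{\alpha_{i-1}\cap\alpha_i}\cap g_{i+1}G_{\alpha_i\cap\alpha_{i+1}}=\varnothing
\qquad(i\in\Z/n).
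\]

\begin{theorem}[{\cite{Ott12}; see also \cite{Ott18}}]\label{thm:otto}
Let $H$ be a finite group generated by a set $E$ of involutions, and let $n\ge2$. There is a finite group $G$, generated by involutions $(g_e)_{e\in E}$, that has no coset cycle of length at most $n$ and admits a homomorphism $G\to H$ with $g_e\mapsto e$.
\end{theorem}

We call the cosets $gG_\alpha$ \emph{standard}.

\begin{lemma}\label{lem:cosets}
Suppose that $G$ has no coset cycle of length at most $4$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $G_\alpha\cap G_\beta=G_{\alpha\cap\beta}$ for all $\alpha,\beta\subset E$.
\item Finitely many pairwise intersecting standard cosets have a common point.
\item There are no standard cosets $(B_i)_{i\in\Z/4}$ with $B_i\cap B_{i+1}\ne\varnothing$ and $B_i\cap B_{i+2}=\varnothing$ for all $i$.
\end{enumerate}
\end{lemma}
\begin{proof}
An element $g\in(G_\alpha\cap G_\beta)\setminus G_{\alpha\cap\beta}$ would give the coset cycle $(1,\alpha),(g,\beta)$. This proves (i).

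Let $(B_i)_{i\in\Z/n}$ be cosets of subgroups $G_{\alpha_i}$, and let $g_i\in B_{i-1}\cap B_i$. If $B_{i-1}\cap B_i\cap B_{i+1}=\varnothing$ for all $i$, then $(g_i,\alpha_i)$ is a coset cycle. The case $n=4$ gives (iii), and the case $n=3$ gives (ii) for three cosets. By (i), a nonempty intersection of two standard cosets is standard. Replacing two members of a family by their intersection therefore proves (ii) by induction.
\end{proof}

\begin{proposition}\label{prop:cubes}
For every connected finite CW complex $T$, there are a connected finite cube complex $Q$ satisfying the no-square condition and a finite group $G_0$ acting on $Q$ without inversions, such that $Q/G_0\simeq T$.
\end{proposition}
\begin{proof}
The cubical barycentric subdivision of a finite simplicial complex embeds in a cube. We may thus assume that $T$ is a subcomplex of $\square=[0,1]^n$ containing an edge. Let $\mathcal C$ be the set of closed cubes of $T$. Let $E$ be the set of transpositions $(\sigma\ \sigma')$ of $\mathcal C$ with $\sigma\cap\sigma'\ne\varnothing$. Since $T$ is connected, $E$ generates a transitive permutation group. Theorem~\ref{thm:otto} gives a finite group $G$ without coset cycles of length at most $4$, whose generators act on $\mathcal C$, from the right, as these transpositions.

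For a face $u$ of $\square$, put
\[
\alpha(u)=\{(\sigma\ \sigma')\in E:u\subset\sigma\cap\sigma'\}.
\]
For $x\in\square$, let $u(x)$ be the smallest face containing $x$. Define $Q=(G\times\square)/{\sim}$, where $(g,x)\sim(g',x)$ if $g^{-1}g'\in G_{\alpha(u(x))}$. This is a finite cube complex whose cubes are the pairs $(gG_{\alpha(u)},u)$. It is connected because every element of $E$ lies in some $\alpha(u)$. The left action of $G$ preserves the projection $Q\to\square$, so it has no inversions.

Let $v$ be a vertex of $\square$ and let $u_1,\dots,u_n$ be the edges at $v$. For nonempty $I\subset\{1,\dots,n\}$, the face $u_I$ spanned by the $u_i$, $i\in I$, satisfies $\alpha(u_I)=\bigcap_{i\in I}\alpha(u_i)$. The simplices of the link of the vertex $(G_{\alpha(v)},v)$ are the pairs $(gG_{\alpha(u_I)},u_I)$ with $g\in G_{\alpha(v)}$. By Lemma~\ref{lem:cosets}(i), this link is the nerve of the indexed family of cosets $gG_{\alpha(u_i)}\subset G_{\alpha(v)}$. Parts (ii) and (iii) of that lemma give the no-square condition.

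Let $G_0$ be the stabilizer in $G$ of an element of $\mathcal C$. Then $Q/G_0$ is the quotient of $\mathcal C\times\square$ in which $(\sigma,x)$ and $(\sigma',x)$ are identified whenever $x\in\sigma\cap\sigma'$. This space is obtained from $T$ by attaching, for each $\sigma\in\mathcal C$, a copy of $\square$ along its face $\sigma$. It deformation retracts onto $T$.
\end{proof}

\subsection{An element of prime order}

For an integer $m\ge5$ and a prime $\ell>m$, let $A$ be the alternating group on $m$ letters, and put
\[
\Phi=A\times A,\qquad \Psi=\Phi^\ell\rtimes\langle c\rangle,
\]
where $c$ has order $\ell$ and shifts the factors cyclically. Let $\omega=e^{2\pi i/\ell}$, and let $\varepsilon:\Psi\to\C^*$ be the character that is trivial on $\Phi^\ell$ and takes $c$ to $\omega$. The Sylow $\ell$-subgroups of $\Psi$ have order $\ell$.

The conjugates of $c$ generate $\Psi$. Indeed, the subgroup they generate contains the elements $(a,a^{-1},1,\dots,1)$, $a\in\Phi$, hence their commutators $([a,b],1,\dots,1)$ with $(b,1,\dots,1)$, and $\Phi$ is perfect.

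Given a homomorphism $\psi:\Gamma\to\Psi$, we also write $\varepsilon$ for $\varepsilon\circ\psi$. An element $\gamma\in\Gamma$ is \emph{distinguished} if it has order $\ell$ and $\varepsilon(\gamma)=\omega$.

\begin{proposition}\label{prop:group}
Let $T$ be a connected finite CW complex. For all sufficiently large $m$ and every prime $\ell>m$, there are a hyperbolic group $\Gamma$, a proper cocompact action of $\Gamma$ on a CAT(0) cube complex $\Xi$ with $\Xi/\Gamma\simeq T$, a homomorphism $\psi:\Gamma\to\Psi$, and a distinguished element $\tau$ with $\psi(\tau)=c$, having the following properties. Here $\Lambda\subset\Gamma$ is the subgroup generated by the elements of finite order, and $\Lambda_\tau$ is the centralizer of $\tau$ in $\Lambda$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item The map $\psi$ is injective on finite subgroups, and it maps a finite normal subgroup $\Delta$ of $\Gamma$ isomorphically onto $(A\times1)^\ell$.
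\item The distinguished elements generate $\Lambda$ and form a single conjugacy class of $\Lambda$.
\item The map $H_*(\Lambda_\tau)\to H_*(\Lambda)$ is an isomorphism.
\end{enumerate}
\end{proposition}
\begin{proof}
Take $Q$ and $G_0$ from Proposition~\ref{prop:cubes}. For $m\ge|G_0|+2$, embed $G_0$ in $A$. Let $H\subset\Psi$ be generated by $(A\times1)^\ell$, by $c$, and by the diagonal copy of $1\times G_0$ in $\Phi^\ell$. Then $H\cong(A^\ell\rtimes\langle c\rangle)\times G_0$ acts on $Q$ through $G_0$.

Start with the disjoint union $\Psi\times_HQ$ of copies of $Q$. For each $\Psi$-orbit of vertices, add a new vertex and join it by an edge to every vertex of that orbit. The resulting cube complex $Q'$ is connected. It satisfies the no-square condition, since only isolated vertices have been added to the old links and the new links are discrete. The group $\Psi$ acts on $Q'$ without inversions and fixes the new vertices. The normal subgroup $(A\times1)^\ell$ acts trivially, and every point is fixed by a conjugate of $c$. The quotient $Q'/\Psi$ is $Q/G_0$ with an edge attached at each vertex, so $Q'/\Psi\simeq T$.

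Let $\Xi$ be the universal cover of $Q'$. Let $\Gamma$ be the group of pairs $(g,\tilde g)$, where $g\in\Psi$ and $\tilde g:\Xi\to\Xi$ lifts the action of $g$, and put $\psi(g,\tilde g)=g$. Then $\Gamma$ acts properly and cocompactly on $\Xi$, so it is hyperbolic, and $\Xi/\Gamma=Q'/\Psi$. The map $\psi$ identifies the stabilizer of a point of $\Xi$ with the stabilizer of its image in $Q'$. Every finite subgroup of $\Gamma$ fixes a point of the CAT(0) space $\Xi$, hence a vertex. Thus (i) holds with $\Delta=\{(g,\mathrm{id}):g\in(A\times1)^\ell\}$, and $\Lambda$ is the subgroup generated by the point stabilizers. Choose $\tau$ with $\psi(\tau)=c$ in the stabilizer of a lift of a new vertex.

Each point stabilizer contains a distinguished element. By Sylow's theorem and the invariance of $\varepsilon$ under conjugation, any two distinguished elements of a point stabilizer are conjugate in that stabilizer. The stabilizers of adjacent vertices have a distinguished element in common. Since $\Xi$ is connected, all distinguished elements are conjugate in $\Lambda$. Each point stabilizer is contained in the stabilizer of a lift of a new vertex. The latter is isomorphic to $\Psi$ and is therefore generated by distinguished elements. This proves (ii).

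The fixed subcomplex $\Xi^\tau$ is convex, hence contractible. We claim that the cellular map
\[
\Xi^\tau/\Lambda_\tau\longrightarrow\Xi/\Lambda
\]
is bijective. It is surjective because every point is fixed by a $\Lambda$-conjugate of $\tau$. Suppose that $x$ and $\lambda x$ lie in $\Xi^\tau$, where $\lambda\in\Lambda$. Then $\tau$ and $\lambda^{-1}\tau\lambda$ both fix $x$, so $\lambda^{-1}\tau\lambda=h\tau h^{-1}$ for some $h$ fixing $x$. The element $\lambda h$ lies in $\Lambda_\tau$ and takes $x$ to $\lambda x$. This proves the claim. Since both actions are proper, the two quotients have the rational homology of $\Lambda_\tau$ and $\Lambda$, and (iii) follows.
\end{proof}

\section{Rationally acyclic compact fibres}\label{sec:fibres}

Homogeneous complex manifolds are Oka. The Oka property passes in both directions along holomorphic coverings and along holomorphic fibre bundles with Oka fibre \cite[\S5.6]{For17}. A flag manifold is covered by affine spaces, so the complement in it of an algebraic subset of codimension at least two is Oka \cite[\S6.4]{For17}. We also use the following result.

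\begin{theorem}[{\cite[Thm.~1.9]{ADGWX26}}]\label{thm:extension}
Let $Y$ be a connected complex manifold and let $S\subsetneq Y$ be a closed analytic subset. If $Y\setminus S$ is Oka, then $Y$ is Oka.
\end{theorem}

\subsection{Compact quotients and free actions}

Suppose that $\C^*$ acts holomorphically, properly and cocompactly on a complex manifold $Y$. For $N\ge2$, put
\begin{equation}\label{eq:sharp}
Y^\sharp=\bigl(Y\times(\C^N\setminus\{0\})\bigr)/\C,
\qquad s\cdot(y,z)=(e^s\cdot y,\,e^{is}z).
\end{equation}

\begin{lemma}\label{lem:sharp}
The space $Y^\sharp$ is a compact complex manifold homotopy equivalent to $Y\times S^{2N-1}$. It is Oka if $Y$ is Oka.
\end{lemma}
\begin{proof}
The group $(\C^*)^2$ acts properly and cocompactly on $Y\times(\C^N\setminus\{0\})$. The map $s\mapsto(e^s,e^{is})$ embeds $\C$ as a closed cocompact subgroup of $(\C^*)^2$. This subgroup acts properly, and it acts freely because it has no nontrivial compact subgroup. Hence $Y^\sharp$ is a compact complex manifold, and the quotient map is a principal $\C$-bundle. The remaining assertions follow, since $\C^N\setminus\{0\}$ is homogeneous.
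\end{proof}

\begin{lemma}\label{lem:free}
For every $r\ge1$, every finite group $\Phi$ acts freely and holomorphically on an $r$-connected compact Oka manifold $U$.
\end{lemma}
\begin{proof}
We use coinduction, as in \cite[\S5.4]{GKW26}. For large $N$, the Calabi--Eckmann manifold $U_0=(\C^N\setminus\{0\})^\sharp$ is $r$-connected. Roots of unity act on it by scalar multiplication in the first factor. This action is free, because $e^{is}=1$ forces $e^s>0$. Thus every subgroup $H\le\Phi$ of prime order acts freely on $U_0$. Let $\Phi$ act by right translation on
\[
U_H=\{u:\Phi\to U_0\mid u(hg)=h\cdot u(g)\text{ for }h\in H,\ g\in\Phi\}\cong U_0^{[\Phi:H]}.
\]
Evaluation at $1$ shows that $H$ acts freely on $U_H$. Take $U=\prod_HU_H$.
\end{proof}

\subsection{Frames over an isotropic Grassmannian}

For $d\ge1$ and $2n+1\ge d^2$, put
\[
\mathbb V=\End(\C^d)\oplus\C^{2n+1-d^2}.
\]
Equip the first summand with the bilinear form $\operatorname{tr}(BB')$ and the second with the standard symmetric form. The group $\SL_d(\C)$ acts orthogonally on $\mathbb V$, by conjugation on the first summand and trivially on the second. Let $X$ be the flag manifold of $n$-dimensional isotropic subspaces of $\mathbb V$. Its dimension is $n(n+1)/2$.

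\begin{proposition}\label{prop:fibre}
Let $r\ge1$ and $m\ge r+4$, let $A$ be the alternating group on $m$ letters, and let $\Phi=A\times A$. For every $d$ and all sufficiently large odd $n$, there are a simply connected compact complex manifold $Y$ with a holomorphic action of $\SL_d(\C)\times\Phi$, and a $\Phi$-invariant, $\SL_d(\C)$-equivariant map $q:Y\to X$, such that:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $q$ is a composition of holomorphic fibre bundles with Oka fibres;
\item $\Phi$ acts freely on $Y$;
\item $Y_{h(A\times1)}$ is $r$-acyclic.
\end{enumerate}
\end{proposition}
\begin{proof}
\emph{The odd Chern characters.} Let $\mathcal W\to X$ be the tautological bundle. Since $X=\mathrm{SO}(2n+1)/\mathrm U(n)$, Borel's theorem \cite{Bor53} shows that $\ch_j(\mathcal W)=0$ for even $j>0$, and that in degrees at most $2n$ the ring $H^*(X)$ is the polynomial ring on the classes $\ch_j(\mathcal W)$ with $j$ odd. The Picard group of $X$ is generated by a line bundle $\mathcal L$ with $\det\mathcal W\cong\mathcal L^{-2}$. The group $\SL_d(\C)$ is simply connected, so its action lifts to $\mathrm{Spin}(\mathbb V)$ and hence to $\mathcal L$.

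\emph{The even Chern characters.} Let $\mathcal S_0$ be the tautological bundle on the Grassmannian of planes in $\C^N$, and let $Y_1$ be obtained by applying \eqref{eq:sharp} to the complement of the zero section in $\det\mathcal S_0$. This is a compact Oka manifold. The pullback of $\mathcal S_0$ defines a map $Y_1\to B\mathrm{SU}(2)$, which is as highly connected as desired when $N$ is large.

On $Y_1^m$, let $\mathcal S$ be the direct sum of the $m$ pullbacks of $\mathcal S_0$, and let $x_1,\dots,x_m$ be their second Chern classes. The group $A$ permutes the factors and the summands. We have
\[
\ch_{2j-1}(\mathcal S)=0,\qquad
\ch_{2j}(\mathcal S)=\frac{2}{(2j)!}\sum_{i=1}^m(-x_i)^j\qquad(j\ge1).
\]
An $A$-invariant polynomial in $x_1,\dots,x_m$ of degree less than $m$ is symmetric. Consequently, in degrees at most $r+2$, the ring $H^*(Y_1^m)^A$ is the polynomial ring on the classes $\ch_{2j}(\mathcal S)$.

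\emph{The frame bundle.} On $X\times Y_1^m$, consider the $\SL_d(\C)\times A$-equivariant bundle
\[
\mathcal E=\mathcal W\oplus\mathcal L\oplus\mathcal S.
\]
Its rank $a=n+1+2m$ is even. Modulo decomposable classes, $\ch_j(\mathcal E)$ is a nonzero multiple of $\ch_j(\mathcal W)$ for odd $j$ and equals $\ch_j(\mathcal S)$ for even $j$. The classifying map
\[
(X\times Y_1^m)_{hA}\longrightarrow B\GL_a(\C)
\]
is therefore an isomorphism on rational cohomology in degrees at most $r+2$. Let $P$ be the frame bundle of $\mathcal E$. Then $P_{hA}$ is the pullback of the contractible universal bundle, so the relative Serre spectral sequence shows that $P_{hA}$ is $r$-acyclic. The base $X\times Y_1^m$ is simply connected, and $c_1(\mathcal E)=-c_1(\mathcal L)$ takes the value $\pm1$ on a $2$-sphere in $X$. Hence $P$ is simply connected.

\emph{A compact quotient.} Let $\mathbb B\subset\GL_a(\C)$ be the group of upper triangular matrices with diagonal
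\[
(e^{s_1},e^{is_1},\dots,e^{s_{a/2}},e^{is_{a/2}}),\qquad s_j\in\C.
\]
It is closed and contractible. The homogeneous manifold $\GL_a(\C)/\mathbb B$ is compact, being a bundle of complex tori over the manifold of complete flags. Thus $P/\mathbb B$ is compact, and $P\to P/\mathbb B$ is an equivariant homotopy equivalence of the underlying spaces.

Put $Y=(P/\mathbb B)\times U$, with $U$ from Lemma~\ref{lem:free}. The group $\Phi$ acts on $P/\mathbb B$ through its first factor and acts freely on $U$. The group $\SL_d(\C)$ acts trivially on $U$. The projection $q:Y\to X$ has the required properties.
\end{proof}

\section{Cocompact domains}\label{sec:domains}

From now on, $T$ and $k$ are as in Theorem~\ref{intro:main}, and $r=k+1$. Fix $m\ge r+4$ and $\ell$ for which Proposition~\ref{prop:group} holds, and retain its notation. In particular, $\ell$ is odd.

\begin{theorem}[{\cite{DFWZ}}]\label{thm:anosov}
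A hyperbolic group acting properly and cocompactly on a CAT(0) cube complex has a projective Anosov representation in $\SL_d(\R)$ for some $d$.
\end{theorem}

Fix such a representation $\rho$ of $\Gamma$. We need only the following standard properties \cite{GGKW17,BPS19}. There are continuous equivariant maps
\[
\xi:\partial\Gamma\to\mathbb P(\R^d),\qquad
\xi^*:\partial\Gamma\to\mathbb P((\R^d)^*)
\]
such that $\xi^*(x)$ annihilates $\xi(x')$ exactly when $x=x'$. If $\gamma_j\to x$ and $\gamma_j^{-1}\to x'$ in $\Gamma\cup\partial\Gamma$, with $x,x'\in\partial\Gamma$, then every limit point of $\rho(\gamma_j)/\|\rho(\gamma_j)\|$ is a nonzero element of $\xi(x)\otimes\xi^*(x')$.

Choose an odd $n\ge d^2+r+2$ for which Proposition~\ref{prop:fibre} holds, and let $q:Y\to X$ be the resulting map. If $\psi(\gamma)=(\varphi_1,\dots,\varphi_\ell)c^j$, let $\gamma$ act on $Y^\ell$ by
\begin{equation}\label{eq:action}
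(\gamma y)_i=(\rho(\gamma),\varphi_i)\cdot y_{i-j},\qquad i\in\Z/\ell.
\end{equation}
This covers the action $(\gamma W)_i=\rho(\gamma)W_{i-j}$ on $X^\ell$.

\subsection{A majority condition}

For $x\in\partial\Gamma$, let $\eta(x)\subset\End(\C^d)\subset\mathbb V$ be the complex line spanned by $\xi(x)\otimes\xi^*(x)$. The lines $\eta(x)$ and $\eta(x')$ are orthogonal exactly when $x=x'$. Put
\[
\Th(x)=\{W\in X^\ell:\eta(x)\subset W_i\text{ for more than $\ell/2$ indices }i\}.
\]
An isotropic subspace contains at most one line $\eta(x)$, so the sets $\Th(x)$ are pairwise disjoint. They satisfy $\gamma\Th(x)=\Th(\gamma x)$, and $\{(x,W):W\in\Th(x)\}$ is closed. Hence
\[
K=\bigcup_{x\in\partial\Gamma}\Th(x),\qquad\Omega=X^\ell\setminus K
\]
are invariant, $K$ is compact, and $\Omega$ is open. The next lemma belongs to the theory of balanced thickenings \cite{GW12,KLP18}. We include a direct proof.

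\begin{lemma}\label{lem:cocompact}
The group $\Gamma$ acts properly and cocompactly on $\Omega$.
\end{lemma}
\begin{proof}
We may assume that $\Gamma$ is infinite.

\emph{Convergence.} Suppose that $\gamma_j\to x$ and $\gamma_j^{-1}\to x'$, where $x,x'\in\partial\Gamma$. We claim that
\begin{equation}\label{eq:convergence}
W^{(j)}\to W\notin\Th(x')\quad\Longrightarrow\quad
\text{all limit points of }\gamma_jW^{(j)}\text{ lie in }\Th(x).
\end{equation}
Divide the action of $\rho(\gamma_j)$ on $\mathbb V$ by $\|\rho(\gamma_j)\|\,\|\rho(\gamma_j)^{-1}\|$. Along a subsequence, these operators converge to an operator of rank one with image $\eta(x)$ and kernel $\eta(x')^\perp$. A maximal isotropic subspace lies in $\eta(x')^\perp$ only if it contains $\eta(x')$. Thus, if $\eta(x')\not\subset W_i$, every limit of $\rho(\gamma_j)W^{(j)}_i$ contains $\eta(x)$. Since $\ell$ is odd, this applies to more than $\ell/2$ indices $i$. This proves \eqref{eq:convergence}, and properness on $\Omega$ follows.

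\emph{Cocompactness.} Fix a word metric, and let $(\,\cdot\,|\,\cdot\,)$ be the Gromov product on $\Gamma\cup\partial\Gamma$ based at $1$. Choose an integer $\delta\ge1$ such that
\[
(a|a'')\ge\min\{(a|a'),(a'|a'')\}-\delta
\]
for all points $a,a',a''$, and such that $(s|x)\ge|s|-\delta$ and $(s^{-1}|s^{-1}x)\le\delta$ whenever $s$ lies on a geodesic ray from $1$ to $x$. Put $R=10\delta$. Fix a distance on $X^\ell$. By compactness and the disjointness of the sets $\Th(x)$, there is $\epsilon>0$ with the following property:
\begin{equation}\label{eq:close}
\begin{gathered}
\text{if $|s|\le R$, $W$ is within $\epsilon$ of $\Th(x)$, and $s^{-1}W$ is within $\epsilon$ of $\Th(x')$,}\\
\text{then }(x'|s^{-1}x)\ge R.
\end{gathered}
\end{equation}
We show that every orbit in $\Omega$ meets the compact set $\{\operatorname{dist}(\cdot,K)\ge\epsilon\}$.

Suppose that the orbit of $W\in\Omega$ does not. Put $\gamma_0=1$. Given $\gamma_i$, choose $x_i\in\partial\Gamma$ such that $\gamma_i^{-1}W$ is within $\epsilon$ of $\Th(x_i)$. Choose $s_i$ of length $R$ on a geodesic ray from $1$ to $x_i$, and put $\gamma_{i+1}=\gamma_is_i$. We prove by induction that
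\begin{equation}\label{eq:forward}
(\gamma_i^{-1}|x_i)\le3\delta.
\end{equation}
This is clear for $i=0$. If it holds for $i$, then $(s_i|x_i)\ge R-\delta$ gives $(\gamma_i^{-1}|s_i)\le4\delta$. Hence
\[
|\gamma_{i+1}|\ge|\gamma_i|+R-8\delta,\qquad
(\gamma_{i+1}^{-1}|s_i^{-1})=R-(\gamma_i^{-1}|s_i)\ge R-4\delta.
\]
By \eqref{eq:close}, $(x_{i+1}|s_i^{-1}x_i)\ge R$. Since $(s_i^{-1}|s_i^{-1}x_i)\le\delta$, we get $(s_i^{-1}|x_{i+1})\le2\delta$. Together with the last display, this gives \eqref{eq:forward} for $i+1$.

In particular, $|\gamma_i|\to\infty$. Pass to a subsequence along which $\gamma_i$ converges and $\gamma_i^{-1}\to x'\in\partial\Gamma$. Since $W\notin K$, property \eqref{eq:convergence} shows that $\gamma_i^{-1}W$ is within $\epsilon$ of $\Th(x')$ for large $i$. Then \eqref{eq:close}, with $s=1$, gives $(x_i|x')\ge R$. As $(\gamma_i^{-1}|x')\to\infty$, we obtain $(\gamma_i^{-1}|x_i)\ge R-\delta$ for large $i$. This contradicts \eqref{eq:forward}.
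\end{proof}

\subsection{The fixed locus}

Let $M\subset Y^\ell$ be the inverse image of $\Omega$, and let $F\subset M$ be the set of points with nontrivial stabilizer.

\begin{proposition}\label{prop:M}
The group $\Gamma$ acts properly and cocompactly on $M$, and the following hold.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Every nontrivial stabilizer is generated by a distinguished element. The set $F$ is a nonempty closed submanifold of codimension at least $r+2$.
\item The manifold $M\setminus F$ is simply connected and Oka.
\item The maps $H_i^\Lambda(F)\to H_i^\Lambda(M)\to H_i(\Lambda)$ are isomorphisms for $i\le r$.
\end{enumerate}
\end{proposition}
\begin{proof}
The first assertion follows from Lemma~\ref{lem:cocompact}, since $M\to\Omega$ is proper and equivariant.

The subspaces $W\in X$ containing a given isotropic line form a submanifold of codimension $n$. Hence the $\SL_d(\C)$-invariant subvariety
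\[
\Sigma_0=\{W\in X:W\cap\End(\C^d)\ne0\}
\]
has codimension at least $n-d^2\ge r+2$. Let $\Sigma\subset X^\ell$ be the union of the sets $\{W_i\in\Sigma_0\}$ and of the Zariski closure of $\{W_2\in\SL_d(\C)\cdot W_1\}$. It also has codimension at least $r+2$, and it contains $K$.

We shall use the following consequence of general position. If an open subset of a complex manifold contains the complement of a closed analytic subset of codimension at least $r+2$, then its inclusion is $(r+1)$-connected.

(i) A stabilizer is finite, so it embeds in $\Psi$ by Proposition~\ref{prop:group}(i). Its image fixes a point of $U^\ell$, where $U$ is the factor of $Y$ on which $\Phi$ acts freely and $\SL_d(\C)$ acts trivially. The image therefore meets $\Phi^\ell$ trivially, and a nontrivial stabilizer is generated by a unique distinguished element. The fixed sets of the distinguished elements are thus pairwise disjoint, and they form a locally finite family by properness. Proposition~\ref{prop:group}(ii) gives
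\begin{equation}\label{eq:induced}
F=\Lambda\times_{\Lambda_\tau}M^\tau.
\end{equation}
By \eqref{eq:action}, the fixed set of $\tau$ in $Y^\ell$ is
\[
\{(y,\rho(\tau)y,\dots,\rho(\tau)^{\ell-1}y):y\in Y\}\cong Y.
\]
Under this identification, $M^\tau$ is an open subset of $Y$ containing $Y\setminus q^{-1}(\Sigma_0)$. Its codimension in $M$ is $(\ell-1)\dim Y\ge r+2$.

(ii) Let $M^*\subset Y^\ell$ be the inverse image of $X^\ell\setminus\Sigma$. A point fixed by a distinguished element $\gamma$ lies over a tuple with $W_2=\rho(\gamma)W_1$. Hence
\[
M^*\subset M\setminus F\subset M\subset Y^\ell.
\]
All these inclusions are $(r+1)$-connected, so $M\setminus F$ is simply connected. The manifold $X^\ell\setminus\Sigma$ is Oka, and so is $M^*$ by Proposition~\ref{prop:fibre}(i). The complement of $M^*$ in $M\setminus F$ is a proper closed analytic subset. Theorem~\ref{thm:extension} shows that $M\setminus F$ is Oka.

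(iii) Since $\SL_d(\C)$ is connected, it acts trivially on $H_*(Y)$. The finite group $\Delta$ therefore acts on $H_*(Y^\ell)$ as $(A\times1)^\ell$ does. By Proposition~\ref{prop:fibre}(iii) and the K\"unneth formula, $M_{h\Delta}$ is $r$-acyclic. The fibration
\[
M_{h\Delta}\longrightarrow M_{h\Lambda}\longrightarrow B(\Lambda/\Delta)
\]
and the isomorphism $H_*(\Lambda)\cong H_*(\Lambda/\Delta)$ show that $H_i^\Lambda(M)\to H_i(\Lambda)$ is an isomorphism for $i\le r$.

The group $\Delta_\tau=\Delta\cap\Lambda_\tau$ is normal in $\Lambda_\tau$, and $\psi$ maps it onto the diagonal copy of $A\times1$ in $\Phi^\ell$. It acts on the homology of the fixed set $(Y^\ell)^\tau\cong Y$ as $A\times1$ does. Hence $(M^\tau)_{h\Delta_\tau}$ is $r$-acyclic, and the same argument gives $H_i^{\Lambda_\tau}(M^\tau)\cong H_i(\Lambda_\tau)$ for $i\le r$. By \eqref{eq:induced}, the composite $H_i^\Lambda(F)\to H_i(\Lambda)$ is then identified with $H_i(\Lambda_\tau)\to H_i(\Lambda)$. This is an isomorphism by Proposition~\ref{prop:group}(iii).
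\end{proof}

\section{The compact manifold}\label{sec:compact}

The quotient $M/\Gamma$ is compact but singular along the image of $F$. We replace $M$ by a weighted version of the deformation to the normal cone, on which the stabilizers act by complex reflections.

\subsection{A weighted deformation}

Let $\Gamma$ act on $M\times\C$ by $\gamma(y,t)=(\gamma y,\varepsilon(\gamma)t)$, and let $\C^*$ act by $\lambda(y,t)=(y,\lambda t)$.

\begin{proposition}\label{prop:D}
There are a complex manifold $D$ with a holomorphic action of $\Gamma\times\C^*$ and an equivariant holomorphic map $b:D\to M\times\C$ with the following properties, where $D_0=b^{-1}(M\times\{0\})$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item The map $b$ is transverse to $M\times\{0\}$ and restricts to a biholomorphism $D\setminus D_0\to(M\setminus F)\times\C^*$.
\item It restricts to a fibre bundle $D_0\to F$ with fibre $\C^\nu\setminus\{0\}$, where $\nu$ is the codimension of $F$.
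\item The group $\Gamma\times\C^*$ acts properly and cocompactly on $D$.
\item The elements of $\Gamma\setminus\{1\}$ with a fixed point in $D$ are the nontrivial powers of the distinguished elements, and $D/\Gamma$ is a complex manifold.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $p\in F$, and let $\gamma$ be the distinguished element fixing $p$. Linearizing its action gives a $\gamma$-invariant chart $O\ni p$ with vector-valued coordinates $(y_0,\dots,y_{\ell-1})$ such that
\[
y_j\circ\gamma=\omega^jy_j,\qquad O\cap F=\{y_1=\dots=y_{\ell-1}=0\}.
\]
Let $D_O$ be the open set of points $(y_0,v,t)$, where $v=(v_1,\dots,v_{\ell-1})\in\C^\nu\setminus\{0\}$ and $t\in\C$, for which
\[
(y_0,tv_1,t^2v_2,\dots,t^{\ell-1}v_{\ell-1})\in O.
\]
Define $b(y_0,v,t)$ to be the pair consisting of this point of $O$ and of $t$. For $t\ne0$, the map $b$ is a biholomorphism onto $(O\setminus F)\times\C^*$.

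Let $(y'_j)$ be a second such chart near a point of $O\cap F$. Give the components of $y_i$ weight $i$, and expand $y'_j$ in powers of $y_1,\dots,y_{\ell-1}$. Since $y'_j\circ\gamma=\omega^jy'_j$, every monomial that occurs has weight congruent to $j$ modulo $\ell$, hence at least $j$. Thus $y'_0$ and $v'_j=y'_j/t^j$ extend holomorphically across $t=0$ as functions of $(y_0,v,t)$. The same holds for the inverse change of coordinates, and $v=0$ corresponds to $v'=0$.

The sets $D_O$ and $(M\setminus F)\times\C^*$ therefore glue to a complex manifold $D$. It is Hausdorff because it maps to $M$ and the inverse images of the sets $O$ and $M\setminus F$ are Hausdorff. Properties (i) and (ii) can be read off in the charts. Conjugation preserves distinguished elements, so the action of $\Gamma$ extends to $D$.

In $D_O$, the group $\C^*$ acts by $v_j\mapsto\lambda^{-j}v_j$ and $t\mapsto\lambda t$. This action is proper, as it is already proper on $\C^\nu\setminus\{0\}$. Every orbit contains a point with $|v|=1$, and over a compact subset of $O$ such points form a compact set. Hence $\C^*$ acts properly on $D$, and $D/\C^*\to M$ is proper. Since $\Gamma$ acts properly and cocompactly on $M$, we obtain (iii).

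The action of $\Gamma$ is free on $D\setminus D_0$. In $D_O$, the generator $\gamma$ of the stabilizer of $p$ acts by
\[
(y_0,v,t)\longmapsto(y_0,v,\omega t).
\]
Thus $(y_0,v,t^\ell)$ are local coordinates on the quotient, which proves (iv).
\end{proof}

\subsection{Topology and the Oka property}

\begin{lemma}\label{lem:topology}
The manifold $D$ is simply connected, and $H_i^\Lambda(D)\to H_i(\Lambda)$ is an isomorphism for $i\le r$.
\end{lemma}
\begin{proof}
By Proposition~\ref{prop:M}(ii), the fundamental group of $D\setminus D_0\cong(M\setminus F)\times\C^*$ is infinite cyclic. It surjects onto $\pi_1(D)$, and it is generated by a meridian of the nonempty divisor $D_0=\{t=0\}$. Hence $D$ is simply connected.

Consider the map of pairs
\[
b:(D,D\setminus D_0)\longrightarrow(M\times\C,M\times\C^*).
\]
The map $D\setminus D_0\to M\times\C^*$ is $(r+1)$-connected, since $F$ has codimension at least $r+2$. It therefore induces isomorphisms on $H_i^\Lambda$ for $i\le r$.

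Since $b$ is transverse to $M\times\{0\}$, it identifies the normal line bundle of $D_0$ with the pullback of that of $M\times\{0\}$. The equivariant Thom isomorphisms then identify the map on relative homology in degree $i$ with
\[
H_{i-2}^\Lambda(D_0)\longrightarrow H_{i-2}^\Lambda(F)\longrightarrow H_{i-2}^\Lambda(M).
\]
For $i\le r+2$, the first arrow is an isomorphism by Proposition~\ref{prop:D}(ii), and the second is an isomorphism by Proposition~\ref{prop:M}(iii). The five lemma gives $H_i^\Lambda(D)\cong H_i^\Lambda(M\times\C)$ for $i\le r$. Apply Proposition~\ref{prop:M}(iii) once more.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{intro:main}]
Put $Z_0=D/\Gamma$. By Proposition~\ref{prop:D}, this is a connected complex manifold on which $\C^*$ acts properly and cocompactly. Put $Z=Z_0^\sharp$, with $N\ge r+2$ in \eqref{eq:sharp}. By Lemma~\ref{lem:sharp}, $Z$ is a compact complex manifold, and there is an $(r+1)$-connected map $Z\to Z_0$.

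\emph{The Oka property.} The complement of the divisor $D_0/\Gamma$ in $Z_0$ has $(M\setminus F)\times\C^*$ as an unramified covering. It is therefore Oka by Proposition~\ref{prop:M}(ii). Theorem~\ref{thm:extension} shows that $Z_0$ is Oka, and Lemma~\ref{lem:sharp} shows that $Z$ is Oka.

\emph{The map to $T$.} The proper smooth $\Gamma$-manifold $D$ has an equivariant triangulation \cite{Ill00}. The fixed set in $\Xi$ of every finite subgroup is nonempty and convex, hence contractible. Induction over the cells gives a $\Gamma$-equivariant continuous map $D\to\Xi$. Let $f$ be the composite
\[
Z\longrightarrow Z_0=D/\Gamma\longrightarrow\Xi/\Gamma\simeq T.
\]

\emph{The fundamental group.} The spaces $D$ and $\Xi$ are simply connected. For both actions, $\Lambda$ is the subgroup generated by the elements with a fixed point; for $D$, this follows from Propositions~\ref{prop:group}(ii) and~\ref{prop:D}(iv). By Armstrong's theorem \cite{Arm68}, the quotients $D/\Lambda$ and $\Xi/\Lambda$ are simply connected. The group $\Gamma/\Lambda$ acts freely and properly on both. They are thus the universal covers of $Z_0$ and $\Xi/\Gamma$, and the map between them is $\Gamma/\Lambda$-equivariant. Hence $f$ induces an isomorphism on fundamental groups.

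\emph{The rational homotopy groups.} The actions are proper and $\Xi$ is contractible. The map $H_i(D/\Lambda)\to H_i(\Xi/\Lambda)$ is therefore the map $H_i^\Lambda(D)\to H_i(\Lambda)$, which is an isomorphism for $i\le r=k+1$ by Lemma~\ref{lem:topology}. So the lift of $f$ to the universal covers is a rational homology isomorphism in these degrees. Serre's form of the Whitehead theorem, applied to the class of torsion groups \cite{Ser53}, shows that $f$ induces isomorphisms on $\pi_i\otimes\Q$ for $2\le i\le k$. The relative rational homology of the universal covers vanishes in degrees at most $k+1$, so the Cartan--Leray spectral sequence gives the assertion about local systems.
\end{proof}

\section{Minimal models and fundamental groups}\label{sec:consequences}

\begin{proof}[Proof of Corollary~\ref{intro:rational}]
A simply connected minimal algebra of finite type is the minimal model of a simply connected CW complex with finite skeleta \cite[\S\S9, 17]{FHT01}. Apply Theorem~\ref{intro:main} to the $(k+2)$-skeleton. The map $f$ induces an isomorphism on the generators of degree at most $k$, which proves (i). The same construction, starting from the minimal model of $(H,0)$, proves (ii).

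For (iii), take $k\ge\dim T$. The homotopy fibre of the rationalization $f_\Q$ is $(k-1)$-connected. By obstruction theory, the map $T\to T_\Q$ lifts to $Z_\Q$, so $f_\Q$ has a right homotopy inverse.

For (iv), recall that the minimal model of a simply connected algebraic manifold has positive weights \cite{Mor78}; see also \cite[\S5.3]{GKW26}. The same is true of a simply connected compact K\"ahler manifold, since it is formal \cite{DGMS75}. A decomposition by positive weights restricts to the subalgebra generated in degrees at most $k$. If this subalgebra is nontrivial, rescaling by the weights gives infinitely many pairwise nonhomotopic automorphisms of it. Arkowitz and Lupton constructed a nontrivial finitely generated simply connected minimal algebra with only finitely many homotopy classes of endomorphisms \cite{AL00}. Apply (i) to this algebra, with $k$ at least the largest degree of a generator.
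\end{proof}

\begin{proof}[Proof of Corollary~\ref{intro:groups}]
Apply Theorem~\ref{intro:main} to a finite $(k+1)$-skeleton of $K(\pi,1)$.
\end{proof}

Rational coefficients are used at two points of the construction: the homology of the finite stabilizers in $\Xi$ is discarded, and the fibre $Y$ is acyclic only after taking invariants under a finite group. The proof therefore leaves the following question open.

\begin{problem}\label{prob:integral}
Given a connected finite CW complex $T$ and $k\ge2$, is there a $k$-connected map to $T$ from a compact Oka manifold, or at least from a compact complex manifold?
\end{problem}

\end{document}
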